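# Spatially coupled LDPC codes over $\mathbb F_q$ saturate to the MAP threshold and universally achieve capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lyu and He proved, under a stability hypothesis, that the belief-propagation (BP) threshold of spatially coupled LDPC codes over $\mathbb F_q$ converges to a threshold $h^{\rm FP}$ defined by a potential. We prove that $h^{\rm FP}$ is the threshold of optimal (MAP) decoding, for every field, all degrees and every complete ordered family of symmetric channels. We remove the stability hypothesis. We also determine the asymptotic gap to the Shannon threshold, which is exponentially small in the check degree, uniformly over channels. The main tool is a proof of the replica-symmetric formula for the conditional entropy of every multi-edge-type LDPC ensemble over $\mathbb F_q$, with no convexity assumption.

## 1. Introduction

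### 1.1 Setting

Logarithms are natural. Let $G$ be the group of maps $t\mapsto a+bt$, $b\ne0$, on $\mathbb F_q$. A *channel* means a memoryless $\mathbb F_q$-input channel that is symmetric under $G$, called a QMSC in [1]. We identify a channel with the law of its posterior vector $\mu$ under uniform input. Channels then form the set $\mathcal X$ of $G$-invariant laws on the probability simplex [1, Prop. IV.4]. We use the following notation.

- $H(x)$ is the conditional entropy of the input, and $J(x)=\log q-H(x)$ is the capacity.
- $\mathfrak B(x)$ is the Bhattacharyya parameter.
- $\Delta_\infty$ and $\Delta_0$ are the perfect and the useless channel.
- $x\preceq y$ means that $y$ is degraded with respect to $x$.
- $x\circledast y$ describes one symbol observed through both $x$ and $y$.
- $x\boxplus y$ describes the sum of two independent uniform symbols, observed through $x$ and $y$ respectively.

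Consider the regular ensemble with variable degree $l\ge2$, check degree $k\ge2$ and uniform nonzero edge labels. Put $r=l/k$. On a channel $c$, with $z=x^{\boxplus(k-1)}$, define
$$T(x)=c\circledast z^{\circledast(l-1)},\qquad \varphi(x)=H(c\circledast z^{\circledast l})-lH(z)+(l-r)H(x^{\boxplus k}).$$
Here $T$ is density evolution (DE) and $-\varphi$ is the potential of [1]. The energy gap is
$$\Delta E(c)=\inf\{-\varphi(x):T(x)=x\neq\Delta_\infty\},\qquad \inf\varnothing=+\infty .$$
A *family* is a set $(c_h)_{0\le h\le\log q}$ ordered by degradation, with $H(c_h)=h$. Put $h^{\rm FP}=\sup\{h:\Delta E(c_h)>0\}$.

The coupled ensemble of [1] has $N=2L$ variable positions and $K=N+w-1$ check positions. The offsets from a variable to its $l$ checks occur in the proportions given by an exchangeable rational law $\pi_w$ on $\{0,\dots,w-1\}^l$. Sockets are matched uniformly at each check position, and variables outside the chain are zero. Write $h^{\rm BP}_{w,L}$ for the threshold of its DE.

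Let $\eta_w$ be the least total-variation distance between $\pi_w$ and a positive integer shift of it in one coordinate. The standard and improved ensembles of [1] have $\eta_w=1/w$ and $\eta_w=l/w$. The uncoupled system is *stable* on $c$ if $l\ge3$, or if $l=2$ and $(k-1)\mathfrak B(c)<1$.

**Theorem A** (Lyu–He [1, Lemma V.3, Theorem V.4, Lemma V.5]).

1. $\Delta E(c_h)>0$ for $h<h^{\rm FP}$. If the system is stable at $h^{\rm FP}$, then $\Delta E(c_h)<0$ for $h>h^{\rm FP}$.
2. If $h<h^{\rm FP}$ and $\frac12l^2k^2\eta_w\log q\le\Delta E(c_h)$, then coupled DE converges to perfect decoding for every $L$.
3. $h^{\rm BP}_{w,L}$ is nonincreasing in $L$. If $\eta_w\to0$ and the system is stable at $h^{\rm FP}$, then $\lim_w\lim_Lh^{\rm BP}_{w,L}=h^{\rm FP}$.

### 1.2 Previous results

The paper [1] does not relate $h^{\rm FP}$ to optimal decoding. It leaves open whether $h^{\rm FP}$ approaches the Shannon threshold $r\log q$ at large degrees.

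For $q=2$, saturation and universality are due to Kudekar, Richardson and Urbanke [2]; the potential proof is due to Kumar, Young, Macris and Pfister [3]. Montanari [4] proved the replica-symmetric lower bound on the conditional entropy under a convexity condition and conjectured equality. See [5] for extensions and [6] for the erasure channel. For binary codes with *even* check degree, Giurgiu, Macris and Urbanke [7] proved that coupled and uncoupled ensembles have the same entropy. They deduced the MAP threshold and, for large degrees, the replica formula. Kasai [8] recently determined the MAP threshold of one binary multi-edge-type family by enumeration, noting that [7] does not directly apply to it.

For nonbinary codes with general-linear labels on the binary erasure channel, saturation to a potential threshold was proved in [9], where equality with the MAP threshold is stated as a conjecture. Nonbinary LDPC codes of large degree are known to approach capacity under maximum-likelihood decoding [10].

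The general replica formulas for sparse inference in [11, 12] assume convexity. Without convexity, Dominguez and Mourrat [13] obtained for the block model a one-sided bound, and a critical-point representation conditional on existence of the limit.

In our setting, the usual interpolation needs $x\mapsto J(x^{\boxplus k})$ to be convex. Over $\mathbb F_4$ this fails for every $k\ge2$. Let $x$ reveal the symbol with probability $\alpha$, reveal its coset modulo a uniformly random additive subgroup of order two with probability $3\beta$, and otherwise reveal nothing. Then
$$J(x^{\boxplus k})=\bigl(3(\alpha+\beta)^k-\alpha^k\bigr)\log2,$$
which is strictly concave along lines where $\alpha+\beta$ is constant.

### 1.3 New results

Send a uniform codeword $X$ and receive $Y$. Let $s(c)$ and $s_{w,L}(c)$ be the large-length limits of the ensemble average of $H(X|Y)$ per transmitted symbol, for the uncoupled and coupled ensembles. Put $h^{\rm MAP}=\sup\{h:s(c_h)=0\}$, and define $h^{\rm MAP}_{w,L}$ likewise.

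**Theorem 1** (saturation to the MAP threshold). For every prime power $q$, all $l,k\ge2$ and every family, these limits exist and the following hold.

(a) $s(c)=\max\{0,-\Delta E(c)\}$ for every channel $c$, and $h^{\rm MAP}=h^{\rm FP}$.

(b) For every $w$ and $\pi_w$, we have $|s_{w,L}(c)-s(c)|\le\frac{w-1}{2L}\log q$ and $\lim_{L\to\infty}h^{\rm MAP}_{w,L}=h^{\rm MAP}$.

(c) If $\eta_w\to0$, then, with no stability hypothesis,
$$\lim_{w\to\infty}\lim_{L\to\infty}h^{\rm BP}_{w,L}=h^{\rm MAP}.$$

(d) For the uncoupled ensemble and $h>h^{\rm MAP}$, every decoder has average block error probability tending to $1$. For $h<h^{\rm MAP}$, the symbol-MAP error probability tends to $0$. So does the block-MAP error probability if $k\ge l\ge3$.

**Theorem 2** (gap to capacity and universality). Given $q$ and $r_0\in(0,1)$, there are $k_0$ and $\theta<1$ such that the following hold whenever $k\ge k_0$ and $r_0\le r<1$.

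(a) For every family, with $c_*=c_{h^{\rm FP}}$,
$$rJ(c_*^{\boxplus k})\ \le\ r\log q-h^{\rm FP}\ \le\ (1+\theta^k)\,rJ(c_*^{\boxplus k})\ \le\ \theta^k .$$

(b) Suppose $\theta^k\le\varepsilon/2$ and $\eta_w\le\varepsilon/(2k^4\log q)$. Then for every $L$, coupled DE converges to perfect decoding on every channel of capacity at least $(1-r)\log q+\varepsilon$.

So a single standard ensemble, with degrees $O(\log\frac1\varepsilon)$ and width $O(\varepsilon^{-1}\log^4\frac1\varepsilon)$, serves all such channels. The first inequality in (a) is Gallager's bound [14]; the theorem shows that it is asymptotically exact. As in [1], statements about BP concern DE, so the length tends to infinity before the number of iterations.

Theorem 1 rests on a general formula. A *multi-edge-type ensemble* has finite sets of colours $e\in\mathcal E$, variable types $\sigma$ and check types $\tau$. Each type has a nonempty list of colours, $\partial\sigma$ or $\partial\tau$, and a positive integer multiplicity, $\nu_\sigma$ or $\nu_\tau$. A variable has one *socket*, and a check one *slot*, for each entry of its list. A variable of type $\sigma$ is sent through a channel $c_\sigma$.

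A *block* consists of $\nu_\sigma$ variables of each type. It has $D_e\ge1$ sockets of colour $e$. We require that $\nu_\tau$ checks of each type have, in total, $D_e$ slots of colour $e$. The ensemble of size $n$ has $n$ blocks and $n\nu_\tau$ checks of each type. Slots and sockets of each colour are matched uniformly, with independent uniform nonzero labels.

For $x,z\in\mathcal X^{\mathcal E}$, let $x^\tau$ be the $\boxplus$-product of the $x_e$ over $\partial\tau$. Let $z^\sigma$ be the $\circledast$-product of $c_\sigma$ and the $z_e$ over $\partial\sigma$. In $x^{\tau\setminus i}$ and $z^{\sigma\setminus i}$ the $i$th list entry is omitted. Density evolution is $T=\mathsf V\circ\mathsf C$, where
$$\mathsf C(x)_e=\frac1{D_e}\sum_{(\tau,i):\,\partial\tau(i)=e}\nu_\tau x^{\tau\setminus i},\qquad 
\mathsf V(z)_e=\frac1{D_e}\sum_{(\sigma,i):\,\partial\sigma(i)=e}\nu_\sigma z^{\sigma\setminus i}.$$
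With $z=\mathsf C(x)$, put
$$\Phi(x)=\sum_\sigma\nu_\sigma H(z^\sigma)-\sum_eD_eH(z_e)+\sum_\tau\nu_\tau(|\partial\tau|-1)H(x^\tau).$$
An *automorphism* permutes colours and types while preserving multiplicities, channels and the lists as multisets. Call $x$ *symmetric* if every automorphism fixes it.

**Theorem 3** (replica-symmetric formula). For every multi-edge-type ensemble over $\mathbb F_q$,
$$\lim_{n\to\infty}\frac1n\,\mathbb E\,H(X|Y)=\max\{\Phi(x):T(x)=x\}.$$
The maximum is attained at a symmetric fixed point.

The main new step is the lower bound in Section 4. It is a discrete maximum principle that uses degradation in place of convexity. It is inspired by Hamilton–Jacobi comparison arguments [13] and adaptive interpolation [15]. The upper bound uses the Aizenman–Sims–Starr scheme [16] with pinning [17], as in [11, 12].

## 2. Channel calculus

We use the following facts from [1]. An *increment* is a signed measure $y-x$ with $x\preceq y$.

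**(F1)** $\mathcal X$ is compact and metrizable in the weak topology, and $H$ is continuous and affine. The operations $\circledast,\boxplus$ are continuous, commutative, associative and bi-affine. Their identities are $\Delta_0,\Delta_\infty$, and their absorbing elements are $\Delta_\infty,\Delta_0$, respectively. All extend linearly to signed measures. [1, §IV-B,C]

**(F2)** $x\preceq y$ holds exactly when $\mu\sim x$ and $\mu'\sim y$ can be coupled with $\mathbb E[\mu|\mu']=\mu'$. This partial order is closed and is preserved by mixtures and by both operations. Monotone sequences converge, and families are continuous in $h$. If $x\prec y$, then $H(x)<H(y)$, and $x\circledast z\prec y\circledast z$ for $z\neq\Delta_\infty$. [1, §IV-D]

**(F3)** Entropy duality [1, Lemma IV.10] says
$$I(v|x):=H(x)-H(x\circledast v)=H(x\boxplus v)-H(v).$$
This is the information gained by observing through $v$ a symbol whose posterior has law $x$. It is affine in each argument and nondecreasing in $x$.

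**(F4)** For increments $\xi,\zeta$ and $z\in\mathcal X$, we have $H(\xi\circledast\zeta)\ge0$ and $H(\xi\boxplus\zeta\boxplus z)\le0$. [1, proof of Lemma V.3(ii)]

**(F5)** $\mathfrak B$ is continuous, strictly increasing under $\prec$, and multiplicative under $\circledast$, with $\mathfrak B(\Delta_\infty)=0$ and $\mathfrak B(\Delta_0)=1$. If $j\mathfrak B(x)\le1/(2q)$, then $\mathfrak B(x^{\boxplus j})\le2j\mathfrak B(x)$. [1, Prop. IV.14, App. II-F]

**(F6)** Write $[u]_t=(1-t)\Delta_\infty+tu$. Let $\mathsf p$ be the channel that reveals a uniformly random pair containing the input. The pairwise error probability $\mathfrak P$ satisfies
$$[\mathsf p]_{2\mathfrak P(x)}\preceq x,\qquad \mathfrak P(x\circledast\mathsf p)=\frac{\mathfrak P(x)}{q-1},\qquad \mathfrak P(x^{\circledast j})^{1/j}\to\mathfrak B(x).$$
[1, Lemmas IV.15 and A2.4, proof of Theorem IV.22]

## 3. Partial systems and decoupling

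Fix a multi-edge-type ensemble. A *system* $\omega$ consists of some number of blocks and a list of *factors*. A factor is either a check or a *probe* $(e,v)$, which has a channel $v\in\mathcal X$ and one slot of colour $e$. There may be fewer slots than sockets. Let $f_e(\omega)\ge0$ be the number of free sockets of colour $e$.

A system defines the following experiment.

- The variables $X_i$ are independent and uniform. Each is observed through its channel.
- The slots of each colour are injected uniformly into the sockets of that colour.
- Each slot has an independent uniform label $g\in G$. If placed on variable $i$, it *reads* $gX_i$.
- A check outputs the sum of its readings. A probe outputs its reading through $v$.

Let $\mathcal O$ consist of the placement, the labels and all outputs. Put
$$\imath=-\log\Pr(X|\mathcal O),\qquad S(\omega)=\mathbb E\,\imath=H(X|\mathcal O).$$
Adding a factor lowers the conditional entropy by between $0$ and $\log q$, even for a fixed placement.

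In the full ensemble, $X$ is uniform on a coset of the code given the check outputs. By translation symmetry of the channels, this experiment is equivalent to sending a uniform codeword. Hence $S=\mathbb E\,H(X|Y)$ for the full ensemble.

All error terms below are uniform over the lists of factors, including the channels of the probes.

**Lemma 4.** In a system with at most $n$ blocks, $\operatorname{Var}\imath=O(n)$.

*Proof.* First condition on the placement and labels. Let $Y_i$ collect the channel and probe outputs at variable $i$. The pairs $(X_i,Y_i)$ are independent and determine $\imath$. Let $\Sigma''$ be the outputs of the checks adjacent to $i$, and $\Sigma'$ the other check outputs. Bayes' rule gives
$$\imath=-\log\Pr(X_{-i}|Y_{-i},\Sigma')-\log\Pr(X_i|\mathcal O)+\log\Pr(\Sigma''|X_i,Y,\Sigma').$$
The first term, call it $\imath_i$, does not involve $(X_i,Y_i)$. The other two have bounded second moments, because $X_i$ and $\Sigma''$ take boundedly many values and $t\log^2t\le1$ on $[0,1]$. By the Efron–Stein inequality, the conditional variance is at most $\sum_i\mathbb E(\imath-\imath_i)^2=O(n)$.

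It remains to bound the variance of the conditional mean. A uniform permutation of $M$ points is a product of transpositions $(1\,t_1)\cdots(M\,t_M)$, with independent $t_i$ uniform on $\{1,\dots,i\}$. Changing one $t_i$ moves at most three slots. Changing one label affects one factor. Either change alters the conditional mean by $O(1)$, so Efron–Stein again gives $O(n)$. ∎

Put $R=\lceil n^{5/6}\rceil$. Call $\omega$ *roomy* if it has at most $n$ blocks and $f_e(\omega)\ge2R$ for all $e$. Let $\omega^P$ be $\omega$ with $P$ additional perfect probes, called *pins*, of every colour. The symbol $\mathbb E_P$ denotes the uniform average over $0\le P<R$.

A *test slot* is placed on a uniform free socket and has a known uniform label, but produces no output. Let $y^P_e(\omega)\in\mathcal X$ be the law of the posterior of the reading of a test slot of colour $e$ in $\omega^P$. Since slots are exchangeable and posteriors form a martingale, (F2) gives
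$$y^{P+1}_e(\omega)\preceq y^P_e(\omega).\tag{1}$$

**Lemma 5** (decoupling). Fix colours $e_1,\dots,e_p$ and a continuous function $\phi$ on the laws on $\mathbb F_q^p$. Attach test slots of these colours to $\omega^P$, and let $\mu$ be the joint posterior of their readings. Uniformly over roomy $\omega$,
$$\mathbb E_P\Bigl|\mathbb E[\phi(\mu)\mid P]-\int\phi(\mu_1\otimes\dots\otimes\mu_p)\prod_{j}y^P_{e_j}(d\mu_j)\Bigr|=o(1).$$

*Proof.* **Step 1: pinning.** Attach $2R$ bundles of test slots to $\omega$, each bundle having one slot of every colour. Let $\Lambda$ be their placement and labels, and let $W_j$ be the readings of bundle $j$. Revealing the first $P$ bundles produces $\omega^P$. By exchangeability, the numbers
$$\alpha_j=H(W_{j+1}|\mathcal O,\Lambda,W_1,\dots,W_j)\in[0,|\mathcal E|\log q]$$
are nonincreasing.

For $b\le R$, let $\mathrm{TC}_P(b)$ be the expected relative entropy, in $\omega^P$, of the joint posterior of $W_{P+1},\dots,W_{P+b}$ with respect to the product of its $b$ marginals. The chain rule and telescoping in $P$ give
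$$\mathrm{TC}_P(b)=\sum_{i=0}^{b-1}(\alpha_P-\alpha_{P+i}),\qquad \mathbb E_P\mathrm{TC}_P(b)=O(b^2/R).\tag{2}$$
Take $b=p$, with the $j$th test slot in bundle $P+j$. By Pinsker's inequality, $\mu$ is within $o(1)$, in mean, of the product of its marginals.

**Step 2: concentration.** Let $\mathcal O^P$ be the observation of $\omega^P$. Let $\hat y_e\in\mathcal X$ be the conditional law, given $\mathcal O^P$, of the posterior at a test slot of colour $e$. Its mean is $y^P_e$.

Fix $v\in\mathcal X$ and add $b=\lceil n^{2/3}\rceil$ probes $(e,v)$, with outputs $Z_1,\dots,Z_b$. Let $\mathcal I$ be the information they give about $X$, conditional on the realized value of $\mathcal O^P$ and averaged over their placement and labels. Then $\mathcal I=\mathbb E[\imath-\imath'|\mathcal O^P]$, where $\imath$ belongs to $\omega^P$ and $\imath'$ to the enlarged system. By Lemma 4, $\operatorname{Var}\mathcal I=O(n)$ for each $P$.

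The $Z_j$ are independent given $X$, the placement and the labels. Hence $bI(v|\hat y_e)-\mathcal I$ is the averaged relative entropy of their joint conditional law with respect to the product of its marginals. It is nonnegative, and by data processing its mean is at most $\mathrm{TC}_P(b)$. So (2) gives
$$\mathbb E_P\mathbb E\,\bigl|I(v|\hat y_e)-I(v|y^P_e)\bigr|=O(b/R+\sqrt n/b)=o(1).\tag{3}$$

The functionals $I(v|\cdot)$ separate the points of $\mathcal X$. To see this, take $f:\mathbb F_q\to(0,1)$. On input $t$, let $v$ output a uniform $g\in G$ and a Bernoulli$(f(gt))$ bit. With $h_2$ the binary entropy,
$$I(v|x)=\int h_2(\langle\mu,f\rangle)\,x(d\mu)-\frac1q\sum_th_2(f(t)).$$
Put $f=\frac13+\epsilon u$ and differentiate at $\epsilon=0$. For $j\ge2$,
$$h_2^{(j)}(\tfrac13)=-(j-2)!\,\bigl[(-1)^j3^{j-1}+(3/2)^{j-1}\bigr]\ne0,$$
and $h_2'(\frac13)\neq0$. So these functionals determine every moment $\int\langle\mu,u\rangle^j\,x(d\mu)$, and hence $x$.

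Fix a metric on $\mathcal X$ and $\delta>0$. By compactness, finitely many of these functionals separate all pairs at distance at least $\delta$, with a positive margin. Thus (3) shows that the distance from $\hat y_e$ to $y^P_e$ tends to $0$ in probability, uniformly in $\omega$.

**Step 3: sampling.** The test slots are sampled without replacement from at least $R$ sockets of each colour. Given $\mathcal O^P$, the marginals of $\mu$ are therefore independent with laws $\hat y_{e_j}$, up to total variation $O(p^2/R)$. Steps 1 and 2 and uniform continuity finish the proof. ∎

## 4. The lower bound in Theorem 3

In this section all systems have exactly $n$ blocks. We compare a predicted entropy $F(\omega)$ with the true entropy.

### 4.1 The predicted entropy

Let $x\in\mathcal X^{\mathcal E}$. Assign the message $x^{\tau\setminus i}$ to the $i$th slot of a check of type $\tau$, the message $v$ to a probe $(e,v)$, and $\Delta_0$ to a free socket. Let $\mathsf C_\omega(x)_e$ be the average of the $nD_e$ messages of colour $e$. Put $T_\omega=\mathsf V\circ\mathsf C_\omega$.

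Set $\gamma_a(x)=H(x^\tau)$ for a check $a$ of type $\tau$, and $\gamma_a(x)=I(v|x_e)$ for a probe $a=(e,v)$. Define
$$\mathcal L_\omega(x,z)=n\sum_\sigma\nu_\sigma H(z^\sigma)+n\sum_eD_eI(z_e|x_e)-\sum_{a\in\omega}\gamma_a(x),$$
$$\Phi_\omega(x)=\mathcal L_\omega(x,\mathsf C_\omega(x)),\qquad F(\omega)=\max\{\Phi_\omega(x):T_\omega x=x\}.$$
The fixed-point set is compact, and it is nonempty by monotone iteration from $\Delta_0$. For the full ensemble, (F3) gives $\Phi_\omega=n\Phi$.

**Lemma 6.**

(i) If $T_\omega x\preceq x$ or $T_\omega x\succeq x$ componentwise, then $\Phi_\omega(x)\le F(\omega)$.

(ii) If the fixed point $x$ attains $F(\omega)$, then adding or removing one factor $a$ gives
$$F(\omega\pm a)\ge F(\omega)\mp\gamma_a(x)-O(1/n).$$

*Proof.* In directions of total mass zero, the two expressions in (F3) give
$$\partial_z\mathcal L_\omega[\zeta]=n\sum_eD_eH\bigl((\mathsf V(z)-x)_e\circledast\zeta_e\bigr),\qquad
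\partial_x\mathcal L_\omega[\xi]=n\sum_eD_eH\bigl((z-\mathsf C_\omega(x))_e\boxplus\xi_e\bigr).$$
The second derivative formula vanishes at $z=\mathsf C_\omega(x)$, so
$$\mathrm d\Phi_\omega(x)[\xi]=n\sum_eD_eH\bigl((T_\omega x-x)_e\circledast\mathrm d\mathsf C_\omega(x)_e[\xi]\bigr).\tag{4}$$

(i) We argue as in [1, Lemma V.3(ii)]. Suppose $x\preceq T_\omega x$. Put $\xi=T_\omega x-x$ and $x_t=x+t\xi$ for $0\le t\le1$. Then $x_t\preceq T_\omega x\preceq T_\omega x_t$. Also $\mathrm d\mathsf C_\omega(x_t)_e[\xi]$ is a nonnegative combination of increments. By (4) and (F4), $\Phi_\omega(T_\omega x)\ge\Phi_\omega(x)$. The iterates are monotone and converge to a fixed point, which proves the claim. If $T_\omega x\preceq x$, both factors in (4) change sign and the same argument applies.

(ii) Put $z=\mathsf C_\omega(x)$ and $z'=\mathsf C_{\omega\pm a}(x)$. Adding a factor replaces some messages $\Delta_0$ by better ones, and removing one does the reverse. So $T_{\omega\pm a}x$ is comparable with $x$, and (i) gives
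$$F(\omega\pm a)\ge\mathcal L_\omega(x,z')\mp\gamma_a(x).$$
Each component of $z'-z$ is $1/n$ times a bounded combination of differences of channels. Expand $\mathcal L_\omega(x,z')$ about $z$. The linear term vanishes because $\mathsf V(z)=x$. The higher terms are $O(n\cdot n^{-2})$. ∎

### 4.2 The true entropy

For roomy $\omega$, put $A(\omega)=\mathbb E_PS(\omega^P)$. Then $A(\omega)=S(\omega)+O(R)$.

**Lemma 7.** Let $\omega$ be roomy and contain a check $a$ of type $\tau$. Put $y^P=y^P(\omega-a)$ and $y=\mathbb E_Py^P$. Then
$$A(\omega-a)\le A(\omega)+H(y^\tau)+o(1).\tag{5}$$
For every probe $(e,v)$ such that $\omega+(e,v)$ is roomy,
$$A(\omega+(e,v))\le A(\omega)-I(v|y_e)+o(1).\tag{6}$$

*Proof.* The difference $S((\omega-a)^P)-S(\omega^P)$ is the conditional entropy of a sum of test readings. By Lemma 5, its average over $P$ is $\mathbb E_PH((y^P)^\tau)+o(1)$.

We use a form of Chebyshev's association inequality. Let $u_1^P,u_2^P$ be channels that both decrease with $P$, with means $\bar u_1,\bar u_2$. For $z\in\mathcal X$ and an independent copy $P'$ of $P$, (F4) gives
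$$\mathbb E_PH(u_1^P\boxplus u_2^P\boxplus z)-H(\bar u_1\boxplus\bar u_2\boxplus z)
=\tfrac12\mathbb E\,H\bigl((u_1^P-u_1^{P'})\boxplus(u_2^P-u_2^{P'})\boxplus z\bigr)\le0 .$$
By (1), every partial product of the $y^P_e$ decreases with $P$. We may therefore replace the terms of $(y^P)^\tau$ by their means, one at a time. This gives $\mathbb E_PH((y^P)^\tau)\le H(y^\tau)$ and proves (5).

The probe lowers $S(\omega^P)$ by exactly $I(v|y_e^P(\omega))$. Let $d=|\partial\tau|$. The output of $a$ can be computed from $d$ further bundles of pins, so $y_e^{P+d}\preceq y_e^P(\omega)$. By (F3), the decrease is at least $I(v|y_e^{P+d})$. Shifting $P$ by $d$ changes the average by at most $d\log q/R$. This proves (6). ∎

### 4.3 A maximum principle

For $j\ge4R$, let $\omega_j$ be the system with $j$ blocks, $(j-4R)\nu_\tau$ checks of each type, and no probes. It has $f_e=4RD_e$. The full ensemble differs from $\omega_n$ by $O(R)$ checks, so
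$$\mathbb E\,H(X|Y)=A(\omega_n)+O(R).\tag{7}$$

**Proposition 8.** Every fixed point $x^*$ of $T$ satisfies $\liminf_n A(\omega_n)/n\ge\Phi(x^*)$.

*Proof.* Choose $C$ with $|F-A|\le Cn$ on all roomy systems. Fix $\epsilon>0$, and let $m(\omega)$ be the number of checks. Define
$$\Pi(\omega)=\epsilon\,m(\omega)+\frac{(2C+2)n}{R^2}\sum_e\bigl(4R-f_e(\omega)\bigr)_+^2,\qquad \Gamma=F-A-\Pi.$$
Choose a roomy $\omega$ at which $\Gamma$ is within $1/n$ of its supremum over roomy systems. For large $n$, the system without factors has $\Gamma\ge-Cn$. A system with some $f_e\le3R$ has $\Gamma\le-Cn-2n$. Hence $f_e(\omega)>3R$ for all $e$, and $\omega$ stays roomy when a probe is added.

We claim that $\omega$ has no checks when $n$ is large. Suppose it has a check $a$ of type $\tau$, with colours $e_1,\dots,e_d$. Let $x$ attain $F(\omega)$, and take $y$ from Lemma 7. Define
$$v_i=y_{e_1}\boxplus\dots\boxplus y_{e_{i-1}}\boxplus x_{e_{i+1}}\boxplus\dots\boxplus x_{e_d}.$$
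By (F3) and telescoping,
$$\sum_{i=1}^d\bigl[I(v_i|y_{e_i})-I(v_i|x_{e_i})\bigr]=H(y^\tau)-H(x^\tau).\tag{8}$$

Consider $d+1$ separate moves from $\omega$: remove $a$, or add one of the probes $(e_i,v_i)$. By Lemmas 6(ii) and 7, the respective changes in $F-A$ are at least
$$H(x^\tau)-H(y^\tau)-o(1)\qquad\text{and}\qquad I(v_i|y_{e_i})-I(v_i|x_{e_i})-o(1).$$
By (8), these changes sum to at least $-o(1)$.

The $d+1$ changes in the vector $(f_e)$ sum to zero. The second term of $\Pi$ has a gradient that is $O(n/R^2)$-Lipschitz in this vector. So the changes in $\Pi$ sum to $-\epsilon+O(n/R^2)=-\epsilon+o(1)$.

Thus the changes in $\Gamma$ sum to at least $\epsilon-o(1)$. But each is at most $1/n$. This contradiction proves the claim.

Since $\omega$ has no checks, $z=\mathsf C_\omega(x)$ does not depend on $x$, and $F(\omega)=n\sum_\sigma\nu_\sigma H(z^\sigma)$. The variables are independent given $\mathcal O$. The messages on the sockets of a given variable are sampled without replacement from lists of length $nD_e$ with means $z_e$. Hence $S(\omega)=F(\omega)+O(1)$, and so $\sup\Gamma\le O(R)$.

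Evaluating $\Gamma$ at $\omega_n$ now gives
$$A(\omega_n)\ge F(\omega_n)-\epsilon n\sum_\tau\nu_\tau-O(R).$$
Removing checks degrades messages, so $T_{\omega_n}x^*\succeq x^*$. Lemma 6(i) gives $F(\omega_n)\ge\Phi_{\omega_n}(x^*)=n\Phi(x^*)+O(R)$. Let $n\to\infty$ and then $\epsilon\to0$. ∎

## 5. The upper bound in Theorem 3

Let $M$ be the maximum of $\Phi$ over symmetric fixed points. These form a compact set, which contains the limit of DE started at $\Delta_0$.

**Proposition 9.** Uniformly for $n^{11/12}\le j<n$, we have $A(\omega_{j+1})-A(\omega_j)\le M+o(1)$.

*Proof.* Put $D=\sum_eD_e$. Let $\omega_-$ have $j$ blocks and $(j-4R-D)\nu_\tau$ checks of each type. Write $y=y^P(\omega_-)$ and $z=\mathsf C(y)$. The vector $y$ is symmetric, because automorphisms preserve the law of $\omega_-^P$. Below, $\approx$ means equality up to an error whose absolute value has $P$-average $o(1)$, uniformly in $j$.

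**Bounded additions.** Suppose we add boundedly many variables and checks to $\omega_-^P$. They interact with the old variables only through a vector $U$ of test readings, with posterior $\mu$.

The change in conditional entropy has the form $\mathbb E\phi(\mu)$ with $\phi$ continuous. The same holds for the expectation of a continuous function of the resulting posterior of a new variable, or of an entry of $U$. Indeed, consider any finite-input experiment with prior $\pi$ and output densities $p_t$. The expectation of $\psi(\text{posterior})$ is $\int\tilde\psi((\pi_tp_t)_t)$, where $\tilde\psi$ is the extension of $\psi$ that is homogeneous of degree one. This is continuous in $\pi$ by dominated convergence.

By Lemma 5, we may therefore compute these quantities, up to $\approx$, as if the entries of $U$ were independent uniform symbols observed through independent channels $y_e$. Only finitely many kinds of addition occur below.

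**The entropy increment.** Adding $D\nu_\tau$ checks of each type gives
$$S(\omega_j^P)-S(\omega_-^P)\approx-D\sum_\tau\nu_\tau H(y^\tau).\tag{9}$$

In $\omega_{j+1}^P$, expose which slots occupy the $D$ sockets of the last block. Given this pattern, the other slots are placed uniformly on the first $j$ blocks. Call the pattern *good* if these sockets belong to $D$ distinct checks. This has probability $1-O(R/j)=1-o(1)$. Up to total variation $o(1)$, each socket of colour $e$ independently receives a slot of kind $(\tau,i)$, where $\partial\tau(i)=e$, with probability $\nu_\tau/D_e$.

For a good pattern, let $\kappa_\tau\le D$ be the number of these checks that have type $\tau$. Delete the last block, its checks, and $(D+1)\nu_\tau-\kappa_\tau$ further checks of each type. What remains is distributed as $\omega_-^P$. For any other pattern, we reach $\omega_-^P$ by boundedly many deletions and by restoring at most $D$ pins. Such patterns therefore contribute $o(1)$ to the entropy difference.

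Each of the further checks contributes $-H(y^\tau)$. Consider a new variable of type $\sigma$, and let $u_1,\dots,u_d$ be the messages $y^{\tau\setminus i}$ of the slots on its sockets. Apply the chain rule, first to this variable and then to $U$. The variable and its checks contribute
$$H(c_\sigma\circledast u_1\circledast\dots\circledast u_d)-\sum_iH(u_i).$$
Average over patterns, using $\mathbb E\kappa_\tau=|\partial\tau|\nu_\tau+o(1)$:
$$S(\omega_{j+1}^P)-S(\omega_-^P)\approx\sum_\sigma\nu_\sigma H(z^\sigma)-\sum_eD_eH(z_e)-\sum_\tau(D+1-|\partial\tau|)\nu_\tau H(y^\tau).$$
Subtracting (9) gives
$$A(\omega_{j+1})-A(\omega_j)=\mathbb E_P\Phi(y)+o(1).\tag{10}$$

**The fixed-point equation.** Attach a test slot of colour $e$ to $\omega_{j+1}^P$, and let $\psi$ be continuous on the simplex. We compute the mean of $\psi$ at its posterior in two ways.

With probability $1-o(1)$, the test slot misses the last block and the pattern is good. Its reading is then an entry of $U$ that no added check uses. So the mean is $\approx\int\psi\,dy_e$.

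The blocks are exchangeable, so the mean is unchanged if we condition the test slot to lie in the last block. It is then uniform on the $D_e$ sockets of colour $e$ in that block, and the other $D-1$ sockets behave as above. So the mean is also $\approx\int\psi\,d\mathsf V(z)_e$. Therefore
$$\mathbb E_P\Bigl|\int\psi\,d(T(y)_e-y_e)\Bigr|=o(1).$$

Apply this to a countable dense set of functions $\psi$. Every weak limit of the law of $y$, along any sequence of pairs $(n,j)$, is then carried by symmetric fixed points. By compactness, $\mathbb E_P\Phi(y)\le M+o(1)$, and (10) completes the proof. ∎

Summing over $j$ gives $A(\omega_n)\le nM+o(n)$, since the initial term is $O(n^{11/12})$. With Proposition 8 and (7),
$$\max_{Tx=x}\Phi(x)\le\liminf\frac{\mathbb EH(X|Y)}n\le\limsup\frac{\mathbb EH(X|Y)}n\le M\le\max_{Tx=x}\Phi(x).$$
This proves Theorem 3. ∎

## 6. Proof of Theorem 1

We first treat the case excluded by the stability hypothesis.

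**Lemma 10.** If $l=2$ and $(k-1)\mathfrak B(c)>1$, then some fixed point has $\varphi>0$.

*Proof.* Choose $\beta$ with $1/(k-1)<\beta<\mathfrak B(c)$, and put $u_j=c^{\circledast j}\circledast\mathsf p$. By (F6), $u_m\succeq[u_0]_{\beta^m}$ for some $m\ge1$. Put
$$u=Z^{-1}\sum_{j=0}^{m-1}\beta^{-j}u_j,\qquad Z=\sum_{j=0}^{m-1}\beta^{-j}.$$
Since $c\circledast u_j=u_{j+1}$, substituting the bound on $u_m$ gives $c\circledast u\succeq[u]_\beta$.

Let $x_t=[u]_t$. Since $u^{\boxplus i}\succeq u$ for $i\ge1$, there is $\delta>0$ such that, for all small $t$,
$$T(x_t)\succeq[u]_{\beta(1-(1-t)^{k-1})}\succeq x_{(1+\delta)t}.$$
Put $\xi=u-\Delta_\infty$. Then $T(x_t)-x_t$ is $\delta t\xi$ plus an increment. By (4) and (F4),
$$\frac{d}{dt}\varphi(x_t)\ge2(k-1)\,\delta t\,H\bigl(\xi\circledast(\xi\boxplus x_t^{\boxplus(k-2)})\bigr).$$
As $t\to0$, the last factor tends to $H(u\circledast u)$, which is positive by (F2). Since $\varphi(x_0)=0$, we get $\varphi(x_t)>0$ for small $t>0$. As $T(x_t)\succeq x_t$, Lemma 6(i) gives the required fixed point. ∎

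**(a)** Theorem 3 with one colour gives
$$s(c)=\max_{Tx=x}\varphi(x)=\max\{0,-\Delta E(c)\}.$$
By Theorem A(1), $s(c_h)=0$ for $h<h^{\rm FP}$.

Let $h>h^{\rm FP}$. If the system is stable at $h^{\rm FP}$, Theorem A(1) gives $s(c_h)>0$. Otherwise $l=2$, and $(k-1)\mathfrak B(c_h)>1$ by (F5). Then Lemma 10 gives $s(c_h)>0$. Hence $h^{\rm MAP}=h^{\rm FP}$.

**(b)** Consider the circular ensemble with $K$ variable positions and $K$ check positions, in which offsets are added modulo $K$. It is a multi-edge-type ensemble. Its colours are the check positions, and a variable type is a position together with a multiset of offsets.

Rotations are automorphisms, so the symmetric vectors are exactly the constant vectors. On these, DE is the uncoupled DE, and $\Phi$ per variable equals $\varphi$. By the last assertion of Theorem 3, the limiting entropy per variable is $s(c)$.

Now give the variables at positions $N+1,\dots,K$ the channel $\Delta_\infty$. Given their values, the remaining variables are uniform on a coset of the terminated code of [1]. So Theorem 3 shows that $s_{w,L}(c)$ exists. Revealing a symbol lowers the entropy by between $0$ and $\log q$, so
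$$Ks(c)-(w-1)\log q\le Ns_{w,L}(c)\le Ks(c).\tag{11}$$
Since $K=N+w-1$ and $0\le s(c)\le\log q$, this gives the stated bound.

By (11), $s_{w,L}(c_h)=0$ for $h<h^{\rm MAP}$. For each $h>h^{\rm MAP}$, it gives $s_{w,L}(c_h)>0$ when $L$ is large. As $s_{w,L}(c_h)$ is nondecreasing in $h$, the thresholds converge.

**(c)** The map $T$ of the ensemble just described is the coupled DE of [1]. If DE started at $\Delta_0$ converges to perfect decoding, then by monotonicity the perfect vector is the only fixed point. Theorem 3 then gives $s_{w,L}=0$. Hence $h^{\rm BP}_{w,L}\le h^{\rm MAP}_{w,L}$, and by (b),
$$\lim_Lh^{\rm BP}_{w,L}\le h^{\rm MAP}\qquad\text{for every }w.$$
For $h<h^{\rm FP}$, Theorem A(1) and (2) give $h^{\rm BP}_{w,L}\ge h$ for all $L$ once $w$ is large. These parts do not require stability. Now apply (a).

**(d)** Let $n$ be the code length. If $s=s(c_h)>0$, every decoder succeeds with probability at most
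$$\Pr(\imath\le sn/2)+e^{-sn/2}.$$
This tends to $0$ by Lemma 4 and Chebyshev's inequality.

For $h<h'<h^{\rm MAP}$ we use the usual area-theorem argument; compare [8]. Let $u$ be the law of the posterior of $gX_i$, for a known uniform $g\in G$, given all observations except $Y_i$, when the channel is $c_h$. It does not depend on $i$.

Replace $c_h$ by $c_{h'}$ one variable at a time. Each step raises the entropy by $H((c_{h'}-c_h)\circledast u')$ for some $u'\succeq u$. By (F4), this is at least $H((c_{h'}-c_h)\circledast u)$. The total rise is $o(n)$, so this last quantity tends to $0$. By (F2) and compactness, $u\to\Delta_\infty$. Thus the symbol error probability tends to $0$.

If $k\ge l\ge3$, then for some $\alpha>0$ the minimum distance exceeds $\alpha n$ with probability tending to $1$ [1, Theorem III.7]. By Markov's inequality, the codeword nearest to the symbol-MAP decisions is correct with probability tending to $1$. ∎

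## 7. Proof of Theorem 2

Let $\mathbf u$ be the uniform probability vector, and put
$$\rho(x)=\frac q{q-1}\int\|\mu-\mathbf u\|_2^2\,x(d\mu).$$
By Parseval and $G$-invariance, $\rho(x)=\int|\hat\mu(\chi)|^2x(d\mu)$ for every nontrivial additive character $\chi$. So $\rho$ is multiplicative under $\boxplus$. It equals $1$ only at $\Delta_\infty$, and $0$ only at $\Delta_0$. We have
$$0\le\rho(x)-\rho(y)\le2\bigl(H(y)-H(x)\bigr)\quad\text{for }x\preceq y,\qquad \tfrac12\rho\le J\le q\rho.\tag{12}$$
The first part follows from [1, Prop. IV.14]. Taking $y=\Delta_0$ gives the lower bound on $J$. The upper bound follows from $\mathrm{KL}\le\chi^2$.

**Lemma 11.** If $x\preceq c$ and $v\in\mathcal X$, then $H((c-x)\boxplus v)\le4q^2\rho(v)\,(H(c)-H(x))$.

*Proof.* Couple $\mu\sim x$ and $\mu'\sim c$ as in (F2), and take $\lambda\sim v$ independently. With $*$ denoting additive convolution,
$$H((c-x)\boxplus v)=\mathbb E\,\mathrm{KL}(\mu*\lambda\,\|\,\mu'*\lambda),\qquad H(c)-H(x)=\mathbb E\,\mathrm{KL}(\mu\|\mu').$$
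Put $t=\|\lambda-\mathbf u\|_2$. If $t\le1/(2q)$, all entries of $\mu'*\lambda$ are at least $1/(2q)$. The $\chi^2$ bound, Young's inequality and Pinsker's inequality give
$$\mathrm{KL}(\mu*\lambda\,\|\,\mu'*\lambda)\le2q\,\|(\mu-\mu')*(\lambda-\mathbf u)\|_2^2\le4qt^2\,\mathrm{KL}(\mu\|\mu').$$
If $t>1/(2q)$, data processing bounds the left side by $\mathrm{KL}(\mu\|\mu')\le4q^2t^2\,\mathrm{KL}(\mu\|\mu')$. Average, using $\mathbb Et^2\le\rho(v)$. ∎

Let $x\ne\Delta_\infty$ be a fixed point on any channel $c$. Put $z=x^{\boxplus(k-1)}$ and $H_j=H(x^{\boxplus j})$. By (F3), $I(z|x)=H_k-H_{k-1}$ and
$$\varphi(x)=H(x)+(l-1)I(z|x)-r\log q+rJ(x^{\boxplus k}).\tag{13}$$
Fix $a>0$ with $3qe^{-a/3}\le\frac14\log q$. Below, "large $k$" depends only on $q$ and $r_0$.

**Step 1: $\rho(x)<1-a/k$ for large $k$.** Otherwise $\rho(z)\ge e^{-2a}$. By compactness, $\mathfrak B(z)\le\beta$ for some $\beta=\beta(q)<1$. Since $l\ge r_0k$, we get $\mathfrak B(x)\le\beta^{l-1}\le1/(2qk)$ for large $k$. Then (F5) gives the contradiction
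$$0<\mathfrak B(x)\le\beta^{l-2}\mathfrak B(z)\le2k\beta^{l-2}\mathfrak B(x)<\mathfrak B(x).$$

**Step 2: the case $H(x)\le\frac12r_0\log q$.** By (F4) with $\xi=\zeta=x-\Delta_\infty$, the sequence $H_j$ is concave. With $j=\lfloor k/2\rfloor\ge k/3$, this gives $I(z|x)\le\frac2kJ(x^{\boxplus j})$. By Step 1 and (12),
$$J(x^{\boxplus k})\le J(x^{\boxplus j})\le qe^{-a/3}.$$
So (13) yields
$$\varphi(x)\le-\tfrac r2\log q+3rqe^{-a/3}\le-\tfrac r4\log q.\tag{14}$$

**Step 3: the case $H(x)>\frac12r_0\log q$.** By compactness and $x\preceq c$, we have $\rho(c)\le\rho(x)\le\rho_0$ for some $\rho_0=\rho_0(q,r_0)<1$. Also
$$H(c)-H(x)=\sum_{i=0}^{l-2}I(z\,|\,c\circledast z^{\circledast i}),$$
and by (F3) each term lies between $I(z|x)$ and $J(z)$. Hence
$$\varphi(x)\le H(c)-r\log q+rJ(x^{\boxplus k}),\qquad H(c)-H(x)\le kq\rho(x)^{k-1}.$$
Replace $x$ by $c$ one term at a time in $x^{\boxplus k}$. Lemma 11 gives
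$$J(x^{\boxplus k})-J(c^{\boxplus k})\le4q^3k^2\rho(x)^{2k-2}.$$
By (12), $\rho(c)\ge(1-2kq\rho_0^{k-2})\rho(x)$. For large $k$ this implies $\rho(x)^k\le2\rho(c)^k\le4J(c^{\boxplus k})$. Therefore
$$J(x^{\boxplus k})\le(1+16q^3k^2\rho_0^{k-2})\,J(c^{\boxplus k}).$$
Fix $\theta\in(\rho_0,1)$. Since $J(c^{\boxplus k})\le q\rho_0^k$, for large $k$ we obtain
$$\varphi(x)\le H(c)-r\log q+(1+\theta^k)rJ(c^{\boxplus k}),\qquad(1+\theta^k)rJ(c^{\boxplus k})\le\theta^k.\tag{15}$$

**Proof of (a).** Use the experiment of Section 3, with code length $n$ and check outputs $\Sigma$. For each graph,
$$H(X|Y,\Sigma)=nH(c)-H(\Sigma|Y).$$
A given check has $k$ distinct neighbours with probability $1-O(1/n)$. Subadditivity of entropy therefore gives Gallager's bound
$$s(c)\ge H(c)-r\log q+rJ(c^{\boxplus k}).$$
Apply it wherever $s(c_h)=0$. By Theorem 1(a) and continuity in $h$, we get the first inequality. In particular $h^{\rm FP}<\log q$.

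For $h>h^{\rm FP}$, Theorem 1(a) gives a fixed point with $\varphi>0$. By (14), it falls under Step 3. Letting $h\downarrow h^{\rm FP}$ in (15) gives the other two inequalities.

**Proof of (b).** Let $H(c)\le r\log q-\varepsilon$; in particular $\varepsilon\le r\log q$. By (14) and (15),
$$\Delta E(c)\ge\min\{\tfrac r4\log q,\ \varepsilon-\theta^k\}\ge\varepsilon/4\ge\tfrac12l^2k^2\eta_w\log q .$$
The mixtures of $c$ with $\Delta_\infty$ and with $\Delta_0$ form a family containing $c$. For this family, (a) gives $H(c)<h^{\rm FP}$. Theorem A(2) now applies. ∎

## References

1. J. Lyu and G. He, *SC-LDPC codes over $\mathbb F_q$: minimum distance, decoding analysis and threshold saturation*, arXiv:2512.24232.
2. S. Kudekar, T. Richardson and R. Urbanke, *Spatially coupled ensembles universally achieve capacity under belief propagation*, IEEE Trans. Inf. Theory 59 (2013).
3. S. Kumar, A. Young, N. Macris and H. Pfister, *Threshold saturation for spatially coupled LDPC and LDGM codes on BMS channels*, IEEE Trans. Inf. Theory 60 (2014).
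4. A. Montanari, *Tight bounds for LDPC and LDGM codes under MAP decoding*, IEEE Trans. Inf. Theory 51 (2005).
5. S. Kudekar and N. Macris, *Sharp bounds for optimal decoding of low density parity check codes*, arXiv:0807.3065.
6. C. Méasson, A. Montanari and R. Urbanke, *Maxwell construction: the hidden bridge between iterative and maximum a posteriori decoding*, IEEE Trans. Inf. Theory 54 (2008).
7. A. Giurgiu, N. Macris and R. Urbanke, *Spatial coupling as a proof technique and three applications*, IEEE Trans. Inf. Theory 62 (2016).
8. K. Kasai, *MacKay–Neal codes achieve capacity under MAP decoding*, arXiv:2610.10277.
9. A. Graell i Amat, I. Andriyanova and A. Piemontese, *Proving threshold saturation for nonbinary SC-LDPC codes on the binary erasure channel*, arXiv:1407.5783; I. Andriyanova and A. Graell i Amat, IEEE Trans. Inf. Theory 62 (2016), 2622–2638.
10. A. Bennatan and D. Burshtein, *On the application of LDPC codes to arbitrary discrete-memoryless channels*, IEEE Trans. Inf. Theory 50 (2004).
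11. A. Coja-Oghlan, F. Krzakala, W. Perkins and L. Zdeborová, *Information-theoretic thresholds from the cavity method*, Adv. Math. 333 (2018).
12. A. Coja-Oghlan, M. Hahn-Klimroth, P. Loick, N. Müller, K. Panagiotou and M. Pasch, *Inference and mutual information on random factor graphs*, STACS 2021.
13. T. Dominguez and J.-C. Mourrat, *Mutual information for the sparse stochastic block model*, arXiv:2209.04513; *Critical point representation of the mutual information in the sparse stochastic block model*, arXiv:2406.15233.
14. R. Gallager, *Low-Density Parity-Check Codes*, MIT Press, 1963.
15. J. Barbier and N. Macris, *The adaptive interpolation method: a simple scheme to prove replica formulas in Bayesian inference*, Probab. Theory Related Fields 174 (2019).
16. M. Aizenman, R. Sims and S. Starr, *Extended variational principle for the Sherrington–Kirkpatrick spin-glass model*, Phys. Rev. B 68 (2003).
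17. A. Montanari, *Estimating random variables from random sparse observations*, Eur. Trans. Telecommun. 19 (2008); P. Raghavendra and N. Tan, *Approximating CSPs with global cardinality constraints using SDP hierarchies*, SODA 2012.
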